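# Discontinuous transition in 2D Potts under weak disorder: breakup length and affine flow of the Wulff shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Potts and FK-percolation models with $q>4$ at the transition point, and perturb the edge weights by independent Gaussian noise of strength $\varepsilon$. Such disorder is known to remove the latent heat in infinite volume. We find the length at which this happens, for every $q>4$. As $\varepsilon\to0$, the whole latent heat survives in boxes of size up to $\exp((t_c-o(1))\varepsilon^{-4/3})$, and none of it survives beyond $\exp((t_c+o(1))\varepsilon^{-4/3})$. The constant $t_c$ is proportional to the time that the order–disorder Wulff shape takes to shrink to a point under the affine curve-shortening flow.

The proof rests on the exact asymptotics of an anisotropic isoperimetric problem in white noise. It reaches the lattice model through the coupling with the Ashkin–Teller random-cluster model.

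## 1. Introduction and results

The $q$-state Potts model on $\mathbb Z^2$ has a first-order transition when $q>4$ [DGH+21]. At the transition point, ordered phases coexist with a disordered one. Dober, Glazman and Ott [DGO25, DGO26] described the boundary between these phases for all $q>4$: it fluctuates like a Brownian curve and is governed by a smooth, strictly convex surface tension. The present article asks what becomes of this coexistence when the couplings are slightly random.

#### Rounding of first-order transitions.

Imry, Ma and Wortis [IM75, IW79] predicted that in two dimensions arbitrarily weak disorder destroys coexistence, by breaking each phase into domains. Much of the physics literature puts the *breakup length* at $\exp(c\varepsilon^{-2})$, for disorder of strength $\varepsilon$ [Bin83, CJ97]. The main rigorous results are the following.

- Aizenman and Wehr [AW90] proved that the latent heat vanishes in infinite volume. Dario, Harel and Peled [DHP24] gave a general quantitative version, with a doubly logarithmic rate.
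- For the random-field Ising model, Ding and Wirth [DW23] showed that the breakup length at zero temperature is $\exp(\Theta(\varepsilon^{-4/3}))$. This was extended to all subcritical temperatures in [DHX23]. The exponent is that of the Leighton–Shor matching theorem [LS89, Tal21].
- Otto, Palmieri and Wagner [OPW25] studied a geometrically linearised, semi-discrete version of the problem and showed that its optimal energy is deterministic to leading order.

We are not aware of a result giving even the exponent for the random-bond Potts model, or the constant in the exponential for any lattice spin system. We obtain both.

#### Renormalisation of the surface tension.

The following heuristic explains the answer. An interface of length $\ell$ and stiffness $r$ that is displaced by $y$ pays about $ry^2/\ell$ and gains about $\varepsilon\sqrt{y\ell}$. Each scale therefore lowers the surface tension by a multiple of $\varepsilon^{4/3}r^{-1/3}$. The stiffness is the radius of curvature of the Wulff shape. So, as the logarithm of the scale grows, the Wulff shape moves inwards with speed proportional to $(\text{curvature})^{1/3}$. Coexistence ends when the shape disappears.

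### 1.1. Potts model and FK percolation

Fix a real $q>4$, and let $(\xi_e)$ be independent standard Gaussian variables indexed by the edges of $\mathbb Z^2$. For a finite edge set $D$ and $b\in\{0,1\}$, define
$$\phi^b_{D,\varepsilon}(\omega)=\frac1{Z^b(D)}\;q^{k^b(\omega)}\prod_{e\in D}\big(\sqrt q\,e^{\varepsilon\xi_e}\big)^{\omega_e},\qquad\omega\in\{0,1\}^D .$$
Here $k^b(\omega)$ counts the clusters meeting $D$ when all edges outside $D$ have state $b$. The model is self-dual in law. For integer $q$ it is the FK representation of the Potts model with couplings $\ln(1+\sqrt q\,e^{\varepsilon\xi_e})$.

Write $\Lambda_L$ both for $[-L,L]^2$ and for the set of edges with midpoint in it. For an edge $e_0$ at the origin, the latent heat at scale $L$ is measured by
$$\Delta_\varepsilon(L):=\mathbb E\big[\phi^1_{\Lambda_L,\varepsilon}(\omega_{e_0})-\phi^0_{\Lambda_L,\varepsilon}(\omega_{e_0})\big].$$
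Let $\phi^0,\phi^1$ be the infinite-volume measures at $\varepsilon=0$. The theorem involves four quantities.

**The density jump** is $\Delta:=\phi^1(\omega_{e_0})-\phi^0(\omega_{e_0})>0$. By Baxter's formula, proved in [DA26], $\Delta=\tanh(\lambda/2)\prod_{n\ge1}\tanh^2(n\lambda)$, where $\sqrt q=2\cosh\lambda$.

**The order–disorder surface tension** $\nu$ is the inverse correlation length of the associated Ashkin–Teller model [DGO25]; see Section 4.1. It is the support function of the Wulff shape $\mathcal W$.

**The extinction time.** Call a norm $\sigma$ on $\mathbb R^2$ *regular* if it is smooth on the unit circle and $r_\sigma:=\sigma+\sigma''>0$ there, with derivatives taken in the angle. The norm $\nu$ is regular. The affine curve-shortening flow is
$$\partial_s\sigma_s=-(r_{\sigma_s})^{-1/3}\ \text{ on the unit circle},\qquad\sigma_0=\sigma. \tag{1.1}$$
It has a smooth solution by regular norms on a maximal interval $[0,T(\sigma))$, and $\sigma_s\to0$ as $s\uparrow T(\sigma)<\infty$ [ST94, And96]. By scaling, $T(c\sigma)=c^{4/3}T(\sigma)$. For the Euclidean norm, $T=3/4$.

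**A universal constant.** Let $W(\varphi)$ be the signed integral of planar white noise between the horizontal axis and the graph of $\varphi:[0,1]\to\mathbb R$. Set $\mathcal D(\varphi)=\frac12\int\varphi'^2$. Let $\mathcal P_M$ consist of the continuous functions that vanish at $0$ and $1$ and are affine on each $[\frac iM,\frac{i+1}M]$. Put
$$a_M:=\mathbb E\max_{\varphi\in\mathcal P_M}\big(W(\varphi)-\mathcal D(\varphi)\big),\qquad a:=\lim_{M\to\infty}\frac{a_M}{\ln M}.$$
We prove that this limit exists in $(0,\infty)$.

**Theorem 1.1.** *Let $q>4$ and*
$$t_c:=\frac{T(\nu)}{a\,(\sqrt2\,\Delta)^{4/3}}.$$
*Take $L=\lfloor\exp(t\varepsilon^{-4/3})\rfloor$ with $t>0$ fixed, and let $\varepsilon\to0$.*

1. *If $t<t_c$, then $\Delta_\varepsilon(L)\to\Delta$. Moreover, there are $C,c>0$ such that, with probability tending to one,*
$$\phi^0_{\Lambda_L,\varepsilon}(x\leftrightarrow y)\le Ce^{-c|x-y|}\quad\text{for all }x,y,$$
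*and the same bound holds for dual connections under $\phi^1_{\Lambda_L,\varepsilon}$.*
2. *If $t>t_c$, then $\Delta_\varepsilon(L)\to0$.*

We have no closed form for $a$. The theorem does not identify the critical behaviour expected beyond the breakup length [CJ97].

### 1.2. Isoperimetry in white noise

The *tile* of an edge is the square of area $1/2$ having that edge as a diagonal. Let $g$ equal $\sqrt2\,\xi_e$ on the tile of $e$; this is a discretised white noise of unit intensity. For a closed polygonal curve $\gamma$, let $\mathsf W(\gamma)$ be the integral of $g$ against the winding number of $\gamma$, and let $\sigma(\gamma)$ be its length in the norm $\sigma$.

**Theorem 1.2.** *The limit $a$ exists in $(0,\infty)$. For every regular norm $\sigma$,*
$$\frac1{(\ln L)^{3/4}}\ \sup_{\gamma\subset\Lambda_L}\frac{\mathsf W(\gamma)}{\sigma(\gamma)}\ \longrightarrow\ \Big(\frac a{T(\sigma)}\Big)^{3/4}\quad\text{in probability as }L\to\infty .$$

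The order $(\ln L)^{3/4}$ is due to [LS89, DW23]. The new content is the limit and its dependence on $\sigma$.

### 1.3. Summary of the paper: what is new?

Over the $\varepsilon^{-4/3}$ scales involved, an optimal interface turns through angles of order one. No single linearisation therefore describes it. We linearise over a bounded range of scales at a time, with a norm that evolves by (1.1). The affine flow also governs convex hull peeling [CS20], for different reasons.

Transferring this to the Potts model for all $q>4$ cannot rely on a cluster expansion. We use instead a continuity argument in the strength of the disorder, together with sharp contour estimates that we derive from [DGO25].

Two devices are borrowed. The cutting of a curve into chord-arc pieces follows Hernandez and Spector [HS24]. The growth of a region by tents, and the monotonicity that makes it work in Section 6, follow [DW23].

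#### Organisation of the article.

Section 2: notation and standard tools.

Section 3: proof of Theorem 1.2.

Section 4: contour estimates without disorder.

Section 5: effect of the disorder on contours.

Section 6: proof of Theorem 1.1.

## 2. Notations and conventions

**Curves.** We write $|\gamma|$ for Euclidean length and $\Lambda_r(x)=x+\Lambda_r$. If $\gamma$ is an open polygonal curve, $\mathsf W(\gamma)$ refers to $\gamma$ closed by its chord. For a set $A$, $\mathsf W(A)=\int_Ag$. By Cauchy–Schwarz,
$$\operatorname{Var}\int gf\le\|f\|_2^2 . \tag{2.1}$$

**Contours.** A *contour* $\Gamma$ is a loop of the FK loop representation that forms the outer boundary of a finite primal cluster. The letter $\Gamma$ also denotes the event that this loop is present. Given this event, the inside and the outside are independent, with wired and free boundary conditions respectively. Let $[\Gamma]$ be the union of the unit squares centred at the vertices inside $\Gamma$. Let $\mathcal L_n(x)$ be the set of contours that surround $x$ and consist of $n=|\Gamma|$ medial edges.

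**FK measures.** We use the FKG inequality and monotonicity in the domain [Gri06]. We also use the following standard consequence, and its dual. If $D'\subset D$, the total variation distance on $\Lambda_r(x)$ between $\phi^0_D$ and $\phi^0_{D'}$ is at most
$$\phi^0_D\big(\Lambda_r(x)\leftrightarrow D\setminus D'\big). \tag{2.2}$$

**Gaussian processes.** A supremum of Gaussian variables with variances at most $V$ deviates from its mean by $u$ with probability at most $2e^{-u^2/2V}$. We use Dudley's entropy bound and the Leighton–Shor estimate in the form given in [DW23]: for independent standard Gaussians $(Y_v)$,
$$\mathbb E\max_{A\subset\Lambda_L\cap\mathbb Z^2}\frac{|\sum_{v\in A}Y_v|}{|\partial A|}\le C(\ln L)^{3/4}, \tag{2.3}$$
where $\partial A$ is the edge boundary. By Talagrand's comparison theorem [Tal21], (2.3) extends to any centred field whose linear combinations are sub-Gaussian, with the right side multiplied by the sub-Gaussian constant.

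**Tents.** Fix $\beta>0$ and $J\in\mathbb N$, and start with $f=0$ on an interval of length $\ell$. For $j=0,\dots,J-1$, go through the $16^j$ intervals $I$ of the equal partition.

- The *tent* over $I$ is the triangle between the current graph and the graph obtained by adding the function with slopes $+\beta,-\beta$ that vanishes outside $I$.
- Its *core* is the part lying over the central quarter of $I$, at height between $\beta|I|/8$ and $\beta|I|/4$ above the current graph.
- The tent is *accepted*, and added to $f$, if the total noise in its core is positive.

Later tents raise the graph by at most $\beta|I|/30$. Hence each tent is disjoint from all earlier cores, and a rejected core stays at vertical distance at least $\beta|I|/12$ above the final graph. By orthogonality, $\int f'^2\le J\beta^2\ell$.

**Constants.** The constants $c,C$ may change from line to line. "With high probability" means with probability tending to one as the noise strength tends to zero.

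## 3. Isoperimetry in white noise

### 3.1. The linearised problem

The process $W(y\,\cdot)$ has the law of $\sqrt y\,W$. Consequently
$$\mathbb E\max_{\mathcal P_M}(W-\kappa\mathcal D)=\kappa^{-1/3}a_M,\qquad\kappa>0. \tag{3.1}$$

**Lemma 3.1.** *For $M$ large, the following hold.*

1. *$c\ln M\le a_M\le C\ln M$.*
2. *$\mathbb E\sup_{b,\varphi}\big(W(b+\varphi)-W(b)-\mathcal D(\varphi)\big)\le a_M+C$, where $\varphi\in\mathcal P_M$ and $b$ is affine with $\|b\|_\infty\le M^{-2}$.*
3. *For each $\eta>0$ there is $C_1$, independent of $M$, and a set $\mathcal F\subset\mathcal P_M$ with these properties. It has at most $M^{CM}$ elements. They vanish on the first and last interval and satisfy $\mathcal D\le C_1\ln M$. Finally, $\mathbb E\max_{\mathcal F}(W-\mathcal D)\ge(1-\eta)a_{M-2}$.*

*Proof.* Consider functions that are piecewise affine with mesh $1/M$ and bounded by $y\ge1$. They form a set of dimension $M+1$, and $\operatorname{Var}(W(\varphi)-W(\psi))=\|\varphi-\psi\|_1$. Dudley's bound gives
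$$\mathbb E\sup_{\|\varphi-\psi\|_\infty\le M^{-2}}|W(\varphi)-W(\psi)|\le CM^{-1/2}\sqrt{\ln(My)} . \tag{3.2}$$

(1) Run the tent construction with $J=\lfloor\log_{16}M\rfloor$ on an interval made of $16^J$ mesh cells. Then $\mathbb EW(f)\ge c\sqrt\beta J$ and $\mathcal D(f)\le J\beta^2$. A small fixed $\beta$ gives the lower bound.

For the upper bound, round the functions with $\mathcal D\le1$ to $M^{CM}$ functions, using (3.2). Replace the regions between their graphs and the axis by unions of cells of side $M^{-2}$. This changes each variable by a Gaussian of variance $O(M^{-2})$, so it costs $o(1)$. The regions have bounded perimeter, so (2.3) yields $\mathbb E\sup_{\mathcal D\le1}W\le C(\ln M)^{3/4}$. By scaling, the supremum over $\mathcal D\le y^2$ has mean at most $C\sqrt y(\ln M)^{3/4}$ and variance at most $Cy$. Summing over dyadic $y$ gives $a_M\le C\ln M$.

(2) Let $\alpha=1/\ln M$. Split the expression into $W(\varphi)-(1-\alpha)\mathcal D(\varphi)$ and
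$$W(b+\varphi)-W(\varphi)-W(b)-\alpha\mathcal D(\varphi).$$
By (3.1) and (1), the first part contributes at most $a_M+C$. By (3.2) and concentration, summed over dyadic values of $\mathcal D$, the second contributes at most $C$.

(3) Let $\varphi^*$ be the maximiser. By (3.1) with $\kappa=1/2$, $\mathbb E\mathcal D(\varphi^*)\le Ca_M$. The Gaussian Poincaré inequality bounds the variance of the maximum by $\mathbb E\|\varphi^*\|_1\le C\sqrt{\ln M}$. By Markov and Cauchy–Schwarz, imposing $\mathcal D\le C_1\ln M$ therefore loses at most $CC_1^{-1/2}a_M$. Rounding values to $M^{-4}\mathbb Z$ loses $o(1)$, by (3.2). Apply this on the middle $M-2$ intervals, which by scaling multiplies the value by $(M-2)/M$. ∎

Let $\underline a$ and $\overline a$ be the lower and upper limits of $a_M/\ln M$. For the rest of the section, fix $t>0$ and set
$$G=\theta\mathsf W,\qquad\delta=\theta^{2/3},\qquad L=\lfloor e^{t/\delta^2}\rfloor,\qquad\theta\to0 .$$

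**Lemma 3.2.** *With high probability, $|\theta g|\le C\delta^{1/2}$ on $\Lambda_{2L}$, and every closed polygonal curve $\gamma\subset\Lambda_{2L}$ with $n$ sides satisfies*
$$|G(\gamma)|\le C\delta^{1/2}\,|\gamma|\,\ln\big(2+\min(n,|\gamma|)\big).$$

*Proof.* Note that $\theta\sqrt{\ln L}\le C\delta^{1/2}$. A union bound gives the first claim. It also gives $|G(\mathcal T)|\le C\delta^{1/2}\operatorname{diam}\mathcal T$ for triangles $\mathcal T$ with integer vertices, and hence for all triangles, by the first claim.

Deleting every second vertex of $\gamma$ thus changes $G$ by at most $C\delta^{1/2}|\gamma|$. Iterating gives the bound with $n$. For the bound with $|\gamma|$, first replace $\gamma$ by the inscribed polygon with unit steps in arc length. This costs at most $C\delta^{1/2}|\gamma|$. ∎

### 3.2. Upper bound

**Proposition 3.3.** *Let $\sigma$ be regular and $\underline a\,t<T(\sigma)$. With high probability, $|G(\gamma)|\le\sigma(\gamma)$ for all closed polygonal curves $\gamma\subset\Lambda_L$.*

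*Proof.* We may replace $\sigma$ by a slightly smaller multiple, and we may reverse $\gamma$. So it suffices to prove $G(\gamma)\le\sigma(\gamma)+C\eta|\gamma|$ for every small $\eta>0$, with $C$ independent of $\eta$.

**Step 1: chord-arc curves.** Among the subarcs of length at least $1$ whose chord is at most $\eta$ times their length, choose a shortest one, $\alpha$. Replace it by its chord, and repeat until the curve has length less than $1$.

The removed arcs have total length at most $|\gamma|/(1-\eta)$, and their chords have total length at most $2\eta|\gamma|$. The value $G(\gamma)$ is the sum of the $G(\alpha)$ and of a term controlled by Lemma 3.2. It is therefore enough to prove
$$G(\alpha)\le\sigma(\alpha)+\eta|\alpha| \tag{3.3}$$
for arcs $\alpha\subset\Lambda_L$ all of whose subarcs of length at least $1$ have chord at least $\eta$ times their length. Such arcs have $|\alpha|\le CL/\eta$. By Lemma 3.2 we may assume $|\alpha|\ge\delta^{-6}$.

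**Step 2: scales.** Fix $s_0\in(\underline at,T(\sigma))$, and take $M$ large with $ta_M/\ln M\le s_0$. From here on, $C$ may depend on $\sigma,t,s_0,\eta$, but not on $M$. The terms $o(1)$ refer to $\theta\to0$ with $M$ fixed.

Let $\ell_k=\delta^{-3}M^k$, and let $k_*$ be maximal with $\ell_{k_*}\le\delta^3|\alpha|$. Then
$$k_*\le\frac t{\delta^2\ln M}.$$
Parametrise $\alpha$ at constant speed in $[\frac12,1]$ by an interval whose length $\Lambda$ is a multiple of $\ell_{k_*}$. Let $\alpha_k$ be its linear interpolation at mesh $\ell_k$, with velocity $v_k$. Then $\eta/2\le|v_k|\le1$. Lemma 3.2 gives
$$|G(\alpha)-G(\alpha_0)|+|G(\alpha_{k_*})|=o(\Lambda). \tag{3.4}$$

Write $\|\cdot\|$ for the root mean square, and $\|\cdot\|_I$ for the same on an interval $I$. The differences $w_k=v_k-v_{k+1}$ are orthogonal, so $\sum_k\|w_k\|^2\le1$. Put $w_{k_*}=v_{k_*}$, and let $j_k$ be the root mean square of the differences between consecutive values of $v_{k+1}$. The function $w_{k+1+i}$ jumps only at a fraction $M^{-i}$ of the mesh points, so $j_k\le2\sum_{i\ge0}M^{-i/2}\|w_{k+1+i}\|$. Hence
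$$y_k:=1+\|w_k\|/\delta\quad\text{and}\quad z_k:=1+j_k/\delta\quad\text{satisfy}\quad\sum_{k<k_*}(y_k^2+z_k^2)\le C\delta^{-2}. \tag{3.5}$$

Let $\sigma_{(k)}$ be the solution of (1.1) at time $k\delta^2a_M\le s_0$.

**Step 3: one segment.** Fix $k$ and write $\ell=\ell_{k+1}$. Take an interval $I$ of length $\ell$. Consider a polygon over $I$ with endpoints $x,x'$, mean velocity $v$, and velocity $v+w$ constant on each of $M$ equal subintervals. Let $\mathbf n$ be the unit normal to $v$ and $r=r_{\sigma_{(k)}}(v/|v|)$. Define its action by
$$\operatorname{Act}=\ell^{-1}G(\text{polygon})-\frac r{2|v|}\,\|w\cdot\mathbf n\|_I^2 .$$

Partition the plane into square cells of side $M^{-3}\delta\ell$. We claim that, for two fixed cells containing $x$ and $x'$,
$$\mathbb E\sup_{x,\,x',\ \|w\|_I\le\delta^{1/5}}\operatorname{Act}\ \le\ \sigma_{(k)}(v)-\sigma_{(k+1)}(v)+C\delta^2 . \tag{3.6}$$
Here $v$ on the right may be any of the values allowed by the two cells.

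To see this, rescale by $|v|\ell$ along $v$ and by $(\theta/r)^{2/3}|v|\ell$ along $\mathbf n$. The vertices then have abscissae $i/M+o(1)$, and the tiles shrink to points. So $\operatorname{Act}/(\delta^2|v|r^{-1/3})$ converges in law, locally uniformly, to
$$W(b+\varphi)-W(b)-\mathcal D(\varphi),\qquad\|b\|_\infty\le M^{-2}.$$
By (2.1) and Dudley's bound, the supremum of the Gaussian part over $\mathcal D\le y^2$ has mean and standard deviation at most $C_M\sqrt y$, for $y\ge1$. The expectations of the suprema therefore converge, uniformly in the position, in $v$ and in $k$. Lemma 3.1(2) now gives (3.6), because (1.1) implies
$$\sigma_{(k)}(v)-\sigma_{(k+1)}(v)=\delta^2a_M|v|r^{-1/3}+o(\delta^2).$$

**Step 4: one scale.** Call an interval $I$ of length $\ell$ *rough* if $\|w_k\|_I>\delta^{1/5}$. Summed over all $k$, the rough intervals have total length at most $\delta^{-2/5}\Lambda$. By Lemma 3.2, their total contribution to $\sum_k(G(\alpha_k)-G(\alpha_{k+1}))$ is $o(\Lambda)$. On them we set $w=0$.

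Let $n=\Lambda/\ell\ge\delta^{-3}$. Fix the cells of the $n+1$ vertices of $\alpha_{k+1}$, and a dyadic number $y$ with $y/2<y_k\le y$. Consider the supremum of $\sum_I\operatorname{Act}$ over all polygons compatible with these data and with the chord-arc condition.

Over each $I$, the fine polygon is a graph over its chord, and encloses area at most $\ell^2\|w\|_I$. By the chord-arc condition, each point lies in at most $C$ of these regions. By (2.1), the variances in the supremum are thus at most
$$C\theta^2\sum_I\|w\|_I\le Cn\delta^4y .$$

A sequence of cells is determined by its first two terms and its second differences. So the number of sequences with $z_k\le z$ is at most $L^C(CzM^3)^{2n}$. Note that $\ln L=o(n)$.

Apply Gaussian concentration, with failure probability $e^{-n}$ after the union bound over cells. Then sum over $k$, $n$, and dyadic $y,z$. With high probability, for all $\alpha$ and $k$,
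$$\frac1n\sum_I\operatorname{Act}\le\frac{\sigma_{(k)}(\alpha_{k+1})-\sigma_{(k+1)}(\alpha_{k+1})}\Lambda+C\delta^2\sqrt{y_k\ln(z_kM)} . \tag{3.7}$$

**Step 5: summation.** The Hessian of $\sigma_{(k)}$ at $v$ is $(r/|v|)\,\mathbf n\otimes\mathbf n$. Use Taylor's formula on intervals that are not rough, and convexity on the rough ones. The quadratic terms in the actions, multiplied by $\ell$, then sum to at most
$$\sigma_{(k)}(\alpha_k)-\sigma_{(k)}(\alpha_{k+1})+o(1)\Lambda\|w_k\|^2 .$$
Inserting this in (3.7), the norms telescope:
$$G(\alpha_0)-G(\alpha_{k_*})\le\sigma(\alpha_0)+o(\Lambda)+C\Lambda\delta^2\sum_{k<k_*}\sqrt{y_k\ln(z_kM)} .$$
By Hölder's inequality and (3.5),
$$\sum_k\sqrt{y_k}\le Ck_*^{3/4}\delta^{-1/2},\qquad\sum_k\sqrt{y_kz_k}\le Ck_*^{1/2}\delta^{-1}.$$
The last term in the previous bound is therefore at most $C\Lambda(\ln M)^{-1/4}$. Taking $M$ large and using (3.4) proves (3.3). ∎

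### 3.3. Construction of an optimal curve

**Proposition 3.4.** *Let $\sigma$ be regular, $\overline a\,t<T(\sigma)$ and $\eta>0$. With high probability there is a simple counterclockwise polygon $P$, within distance $o(L)$ of $\partial\Lambda_L$, such that*
$$\sigma(P)-G(P)\le\sigma_{\overline at}(\partial\Lambda_L)+\eta L,\qquad|P|\le C_\eta L .$$
*Its angles are within $o(1)$ of $\pi$ or $\pi/2$. Its side lengths, and the distances between non-adjacent sides, tend uniformly to infinity.*

*Proof.* Choose $M$ large and $\mathcal F$ as in Lemma 3.1(3), so that $a^\flat:=\mathbb E\max_{\mathcal F}(W-\mathcal D)$ is close to $\overline a\ln M$ in ratio. The constant $C_1$ is fixed before $M$. Let $k_*$ be maximal with $LM^{-k_*}\ge\delta^{-3}$, and let $\sigma_{(k)}$ be the solution of (1.1) at time $k\delta^2a^\flat$.

Start from $P_{k_*}=\partial\Lambda_L$. Given $P_k$, we build $P_{k-1}$ by refining each side $u$. Let $r$ be the value of $r_{\sigma_{(k-1)}}$ in the direction of $u$. Replace $u$ by the graph over $u$ of a profile $\varphi\in\mathcal F$, scaled by $|u|$ along $u$ and by $(\theta/r)^{2/3}|u|$ across it. Choose $\varphi$ to attain
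$$\Phi_u:=\max_{\varphi\in\mathcal F}\Big(G(\text{graph})-\delta^2r^{-1/3}|u|\,\mathcal D(\varphi)\Big).$$
Set $P=P_0$.

*Geometry.* Profiles vanish on their end intervals, so the angle at a vertex never changes once the vertex is created. Attach to each side the rhombus that has it as long diagonal and has angle $\pi/10$ at its tips. For small $\theta$, the rhombi of the children of $u$ lie in that of $u$, and two of them meet only at a common vertex. By induction, $P_k$ is simple and the refinements of different sides take place in disjoint regions.

For two non-adjacent sides, consider the first generation at which their ancestors are distinct and non-adjacent. The rhombi of these ancestors are at distance at least $c_M\delta^{-3}$.

Let $n$ be the number of sides. Each step multiplies $n\sum_u|u|^2$ by at most $1+CC_1\delta^2\ln M$. Hence
$$|P_k|^2\le n\sum_u|u|^2\le CL^2, \tag{3.8}$$
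where $C$ depends on $C_1$ but not on $M$.

*Energy.* For a fixed side $u$, the rescaling used for (3.6) gives
$$\mathbb E\Phi_u=\sigma_{(k-1)}(u)-\sigma_{(k)}(u)+o(\delta^2|u|).$$
For a fixed polygon $P_k$, the sum $\sum_u\Phi_u$ is a maximum of Gaussian variables with variances at most $C\delta^4\sqrt{\ln M}\sum_u|u|^2$. The number of possible polygons $P_k$ is at most $|\mathcal F|^{n/(M-1)}\le M^{Cn}$. So, outside an event of probability $e^{-1/\delta}$, the sum falls below its mean by at most
$$C\delta^2(\ln M)^{1/4}\Big((n\ln M+\delta^{-1})\sum_u|u|^2\Big)^{1/2}$$
for all of them at once. By (3.8), these errors add up over $k$ to at most $CL(\ln M)^{-1/4}+o(L)$.

By Taylor's formula, the refinement of $u$ increases $\sigma_{(k-1)}$ by $\delta^2r^{-1/3}|u|\mathcal D(\varphi)+o(\delta^2|u|)$. Telescoping,
$$\sigma(P_0)-G(P_0)\le\sigma_{(k_*)}(\partial\Lambda_L)-G(\partial\Lambda_L)+CL(\ln M)^{-1/4}+o(L).$$
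Finally, $G(\partial\Lambda_L)=o(L)$ by Lemma 3.2, and $k_*\delta^2a^\flat$ is as close to $\overline at$ as we wish. ∎

*Proof of Theorem 1.2.* Recall that $\theta=(1+o(1))(t/\ln L)^{3/4}$. Letting $t\uparrow T(\sigma)/\underline a$ in Proposition 3.3 gives the upper bound $(\underline a/T(\sigma))^{3/4}$.

Letting $t\uparrow T(\sigma)/\overline a$ in Proposition 3.4 makes $\sigma_{\overline at}$ tend to zero. Since $\sigma(P)\ge cL$, this gives the lower bound $(\overline a/T(\sigma))^{3/4}$. The two bounds force $\underline a=\overline a$, and this value lies in $(0,\infty)$ by Lemma 3.1. ∎

## 4. Contours of the pure model

### 4.1. Input from [DGH+21, GP23, DGO25]

**Exponential decay** [DGH+21]. Connection probabilities decay exponentially under $\phi^0$. So do dual connection probabilities under $\phi^1$.

**Heights** [BKW76, GP23]. Sample $\omega\sim\phi^0$ and give height $1$ to the infinite dual cluster. On entering a loop, change the height by $-1$ with probability $e^\lambda/\sqrt q$, and by $+1$ otherwise, independently for each loop. Call the result $h$.

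The same procedure applied to $\phi^1$, with height $2$ on the infinite cluster, produces the law of $2-h$. In both cases, given the heights, the edges are independent and follow the same rule, which depends only on the height differences in their tile. Define spins $s=+1$ where $h\equiv0,1\pmod4$, and $s=-1$ elsewhere. Write $s_\bullet$ and $s_\circ$ for the primal and dual spins. They determine the height differences.

**Ashkin–Teller random-cluster model** [DGO25, Lemma 5.4, Proposition 5.12]. From $h$ one samples a pair $\omega_\tau\subset\omega_{\tau\tau'}$, conditionally independently of $\omega$. Given the pair, $s_\bullet$ is constant on each cluster of $\omega_{\tau\tau'}$. It equals $+1$ on the infinite cluster and is independent and uniform on the finite ones. The same holds, independently, for $s_\circ$ and the clusters of $\omega_\tau^*$.

Set $\zeta=\omega^*_{\tau\tau'}$. It contains the domain walls of $s_\bullet$. By [DGO25, Section 3, Theorem 7.1], the following hold.

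- The pair satisfies the FKG inequality, and $\zeta$ has the law of $\omega_\tau$ up to a shift.
- The rate $\nu(x)=-\lim\frac1n\ln\mathbb P(0\leftrightarrow nx\text{ in }\omega_\tau)$ is a regular norm with the symmetries of $\mathbb Z^2$, and $\mathbb P(0\leftrightarrow x\text{ in }\omega_\tau)\le e^{-\nu(x)}$.
- *Ratio weak mixing.* Let an event depend on an edge set $F$. Conditioning on the pair at distance at least $d$ from $F$ changes its probability by a factor of at most $2$, provided that $C|F|e^{-cd}$ is small.

### 4.2. Good blocks

Fix a large integer $K$. Realise the uniform signs and the edge rule through independent variables attached to vertices and edges. Call $x\in K\mathbb Z^2$ *good* if two conditions hold.

1. Neither $\omega_\tau$ nor $\zeta$ has a path of diameter $K/10$ in $\Lambda_{4K}(x)$. In that case exactly one cluster of $\omega_{\tau\tau'}$ meeting $\Lambda_{3K}(x)$ is not enclosed by a small circuit of $\zeta$, and likewise for $\omega_\tau^*$. Call these two clusters *large*.
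2. For each of the four ways of giving signs to the large clusters, the resulting $\omega$ has the following property in $\Lambda_{2K}(x)$. If the product of the signs is $+1$, it has no open path of diameter $K/10$. If the product is $-1$, it has no dual-open path of that diameter.

Reversing one family of spins reverses all height differences, and so turns $\phi^0$ into $\phi^1$. Thus $x$ is good with probability tending to one as $K\to\infty$.

Goodness is a local event. By ratio weak mixing and [LSS97], the good points dominate a Bernoulli field of density close to one. For a given family of points, this remains true after conditioning on the pair at distance at least $10K$ from that family. Neighbouring good points have the same large clusters.

**Lemma 4.1.** *We have $\sum_{\Gamma\in\mathcal L_n(0)}\phi^0(\Gamma)\le Ce^{-c_1n}$ for some $c_1>0$.*

*Proof.* Given $\Gamma$, the outside is dominated by $\phi^0$. So $\Gamma$ is the outermost loop around $0$ with conditional probability at least $c>0$. It therefore suffices to bound the length of that loop.

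A contour of diameter at least $10K$ is bordered by an open path and a dual-open path. Hence $x$ is not good whenever the contour meets $\Lambda_K(x)$. These points form a connected set of size at least $cn/K^2$, and a Peierls bound concludes. ∎

### 4.3. Upper bound on contour weights

Parts of a contour that enclose almost no area should not be charged. We therefore use the relaxed tension
$$\nu_\kappa(\Gamma):=\inf_{u\in BV}\Big(\int\nu(Du)+\kappa\,\|u-\mathbf 1_{[\Gamma]}\|_1\Big).$$

**Proposition 4.2.** *For each $\eta>0$ there are $\kappa,c,C>0$ such that, for all $n$,*
$$\sum_{\Gamma\in\mathcal L_n(0)}\phi^0(\Gamma)\,e^{(1-\eta)\nu_\kappa(\Gamma)}\le Ce^{-cn}.$$

*Proof.* We show that for every $\eta'>0$ there is $\kappa>0$ such that, for all $m\ge0$,
$$\sum_{\Gamma\in\mathcal L_n(0):\ \nu_\kappa(\Gamma)\ge m}\phi^0(\Gamma)\le C\,e^{-(1-\eta')m+\eta'n}. \tag{4.1}$$
Take the geometric mean of (4.1) and Lemma 4.1, with weights $1-\eta/2$ and $\eta/2$. For $\eta'\ll\eta c_1$, this implies the proposition.

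Let $K$ be large and $N=K^2$. We may assume $n\ge N$.

**Step 1: from the contour to domain walls.** Condition on $\Gamma$. With probability at least $c$, it is outermost and the height rises from $1$ to $2$ across it. Condition on this too.

Let $r\le d(x,\Gamma)/10$. By (2.2) and exponential decay, the heights in $\Lambda_r(x)$ are determined by small loops, up to an error $Ce^{-cr}$. Hence an event about $s_\bullet$ in $\Lambda_r(x)$ has conditional probability at most $Cp+Ce^{-cr}$. Here $p$ is its unconditional probability for $s_\bullet$ if $x$ is outside $\Gamma$, and for $-s_\bullet$ if $x$ is inside.

Obtain $\tilde s$ from $s_\bullet$ by erasing all components of the domain walls with diameter at most $2N$. This is a local operation, and unconditionally $\tilde s(x)=+1$ with probability at least $1-Ce^{-cN}$.

Let $U$ be the union of the squares of a grid of mesh $N$ that lie within distance $100N$ of $\Gamma$. Let $B$ coincide with $\{\tilde s=-1\}$ in $U$, and with $[\Gamma]$ outside $U$. Then $\partial B\subset\mathcal C\cup\mathcal M$, where

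- $\mathcal C\subset\zeta$ consists of the domain walls of $\tilde s$ within distance $200N$ of $\Gamma$;
- $\mathcal M\subset\partial U$ is the set where the two definitions disagree.

An edge at distance $d$ from $\Gamma$ belongs to $\mathcal C$ with conditional probability at most $Ce^{-c\min(d,N)}$. Also $\mathbb E|\mathcal M|\le Cne^{-cN}$. So, with conditional probability at least $1/2$,
$$|\mathcal C|\le Cn,\qquad|\mathcal M|\le n/N, \tag{4.2}$$
where $C$ does not depend on $K$.

**Step 2: from domain walls to crossings.** Let $u$ be the average of $\mathbf 1_B$ over squares of side $N$. By (4.2), $\|u-\mathbf 1_{[\Gamma]}\|_1\le CNn$. Taking $\kappa=N^{-2}$ gives $\int\nu(Du)\ge m-Cn/N$.

For a square $Q$ of side $N$, let $V(Q)$ be the total displacement of the oriented curves $\partial B\cap Q$. Up to a rotation by $\pi/2$, the values of $Du$ are the vectors $N^{-2}V(Q)$.

Consider the periodic array of squares of side $N$ and period $N+K$. Let $\iota$ be the number of points where $\mathcal C$ crosses their boundaries. Averaged over translations of the array, $\sum_Q\nu(V(Q))$ equals $(1+K/N)^{-2}\int\nu(Du)$, and $\iota$ is at most $Cn/N$. So some translation satisfies
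$$\sum_Q\nu(V(Q))-10K\iota\ \ge\ (1-\tfrac{\eta'}4)m-Cn/K . \tag{4.3}$$

Fix a finite set $\mathcal N\subset\partial\mathcal W$ with $\max_{p\in\mathcal N}p\cdot x\ge(1-\eta'/4)\nu(x)$ for all $x$. For each $Q$, take $p=p_Q\in\mathcal N$ attaining this maximum at $x=V(Q)$.

A line meets $Q$ in a segment, and the signed number of crossings of that segment by $\partial B$ is $0$ or $\pm1$. Integrating over the lines $\{p\cdot x=\text{const}\}$ shows that $p\cdot V(Q)$ is at most the Lebesgue measure of the image of $\partial B\cap Q$ under $x\mapsto p\cdot x$.

The set $\mathcal M$ contributes at most $Cn/N$ in total. Every component of $\mathcal C\cap Q$ reaches $\partial Q$, so $\mathcal C$ contributes at most $\iota$ intervals in total.

Put $K'=K+\sqrt K$, and consider the slabs
$$\{x\in Q:\ iK'\le p_Q\cdot x\le iK'+K\},\qquad i\in\mathbb Z .$$
An interval of length $l$ contains the ranges of at least $l/K'-2$ of them. By (4.3), the number $m'$ of slabs crossed by $\zeta$ satisfies
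$$m'K\ge(1-\eta')m-Cn/K .$$

**Step 3: cost of the crossings.** Enlarging the squares by one unit, we may take their corners to be integer. Since $p\cdot x\le\nu(x)$, a given slab is crossed with probability at most $CN^4e^{-K}$. Distinct slabs are at distance at least $c\sqrt K$. By ratio weak mixing, $m'$ given slabs are all crossed with probability at most $(CN^4e^{-K})^{m'}$.

The squares meeting $U$ form a connected family of at most $Cn/N$ squares, within distance $Cn$ of the origin. They contain at most $Cn/K$ slabs. The number of choices for the translation, the family, the vectors $p_Q$ and the crossed slabs is therefore at most $C_Kn^2e^{Cn/K}$.

The outermost loop around $0$ is unique. So the left side of (4.1) is at most
$$C_Kn^2\exp\big(-(1-\eta')m+Cn\ln K/K\big).$$
For $K$ large, this proves (4.1). ∎

### 4.4. Lower bound on contour weights

**Proposition 4.3.** *For each $\eta>0$ there are $w,\ell_0$ with the following property. Let $P$ be a simple polygon with angles in $[\pi/3,5\pi/3]$, whose sides and distances between non-adjacent sides are at least $\ell_0$. Then, with $\phi^0$-probability at least $e^{-\nu(P)-\eta|P|}$, some contour stays within distance $w$ of $P$ and surrounds all points inside $P$ at distance more than $w$ from it.*

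*Proof.* Place dual vertices along $P$ at a large fixed spacing. By the definition of $\nu$, there is $w_0$ such that consecutive ones $x,y$ are connected in $\zeta$, within distance $w_0$ of $P$, with probability at least $e^{-\nu(y-x)-\eta|y-x|/4}$. By FKG, $\zeta$ contains a circuit following $P$ within distance $w_0$ with probability at least $e^{-\nu(P)-\eta|P|/2}$.

Take $K\gg w_0$. Choose two circuits of $K\mathbb Z^2$ that follow $P$ at distance between $20K$ and $30K$, one inside and one outside. Given the previous event, all their points are good with probability at least $2^{-C|P|/K}$.

The large $\omega_{\tau\tau'}$-cluster of the inner circuit is enclosed by a circuit of $\zeta$. So it is finite, it differs from that of the outer circuit, and its sign is independent and uniform. With conditional probability at least $1/4$, the product of the large signs is therefore $+1$ on the outer circuit and $-1$ on the inner one.

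In that case $\omega$ has a dual-open circuit along the outer one and an open circuit along the inner one. The outer boundary of the cluster of the open circuit is the required contour, with $w=40K$. ∎

## 5. Contours in weak disorder

From now on, set
$$\theta=\sqrt2\,\Delta\,\varepsilon,\qquad G=\theta\mathsf W .$$
The integral of $\theta g$ over the tile of $e$ is then $\Delta\varepsilon\xi_e$. Also, $t<t_c$ is equivalent to $a\theta^{4/3}\ln L<T(\nu)$ in the limit, when $\ln L\sim t\varepsilon^{-4/3}$.

For $u\in[0,1]$, let $\mu^b_u$ be the measure $\phi^b$ tilted by $\exp(u\varepsilon\sum_{e\in\Lambda_L}\xi_e\omega_e)$.

**Proposition 5.1.** *Let $t<t_c$ and $\ln L\sim t\varepsilon^{-4/3}$. There are $C_0,c_0>0$ such that, with high probability, the following hold.*

1. *For all $u\in[0,1]$, $x$ and $r$,*
$$\mu^0_u\big(x\leftrightarrow\partial\Lambda_r(x)\big)\le C_0e^{-c_0r}, \tag{5.1}$$
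*and the same holds for dual connections under $\mu^1_u$.*
2. *For all contours $\Gamma$ and all $u\in[0,1]$, with a uniform $o(1)$,*
$$\Big|\ln\frac{\mu^0_u(\Gamma)}{\phi^0(\Gamma)}-u\,G([\Gamma]\cap\Lambda_L)\Big|\le o(1)\,|\Gamma| . \tag{5.2}$$

*Proof.* Choose $\eta>0$ so that Proposition 3.3 applies to $(1-\eta)\nu$. Let $\kappa,c,C$ be given by Proposition 4.2 for this $\eta$. Set $c_0=c/4$, and choose $C_0$ so that $\sum_{n\ge r}Ce^{-cn/2}\le\frac12C_0e^{-c_0r}$ for all $r$.

**Step 1: conditions on the noise.** With high probability, $\varepsilon|\xi_e|\le C\varepsilon^{1/3}$ on $\Lambda_{2L}$, and the conclusion of Proposition 3.3 holds. Intersecting a set with $\Lambda_L$ does not increase its $\nu$-perimeter. By approximation and the coarea formula,
$$|G([\Gamma]\cap\Lambda_L)|\le(1-\eta)\,\nu_\kappa(\Gamma)\quad\text{for all }\Gamma. \tag{5.3}$$

We also need to control the nonlinear response to the noise. Let $B(e,r)$ be the set of edges whose midpoints are within Euclidean distance $r$ of that of $e$. Put
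$$d_{e,r}(u)=\phi^1_{B(e,r),u\varepsilon}(\omega_e)-\phi^0_{B(e,r),u\varepsilon}(\omega_e),\qquad d_{e,-1}=0 .$$
Let $\chi_{e,r}(u)$ be
$$\big(d_{e,r}(u)-d_{e,r-1}(u)\big)-\big(d_{e,r}(0)-d_{e,r-1}(0)\big),$$
truncated to $[-b_r,b_r]$. Here $b_r=C_2\min\big(e^{-c_0r/2},(r+1)^2\varepsilon^{1/3}\big)$, and $C_2$ is a large constant. Define
$$Y_e(u)=\varepsilon\xi_e\sum_{r\ge0}\chi_{e,r}(u).$$

Rotate the plane by $\pi/2$ about the midpoint of $e$, and reverse the sign of the noise. This preserves the law of the noise. By duality it fixes every $d_{e,r}(u)$, while it reverses $\xi_e$. Hence $\xi_e\chi_{e,r}(u)$ is centred.

For fixed $r$, these variables split into $C(r+1)^2$ families, each consisting of independent variables bounded by $b_r|\xi_e|$. So the field $Y(u)$ is sub-Gaussian with constant
$$C\varepsilon\sum_r(r+1)b_r=o(\varepsilon).$$
Apply the sub-Gaussian form of (2.3) to horizontal and vertical edges separately, and then Markov's inequality. With high probability,
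$$\int_0^1\max_{A\subset\Lambda_L\cap\mathbb Z^2}\frac1{|\partial A|}\Big|\sum_{e\text{ starting in }A}Y_e(u)\Big|\,du=o(1), \tag{5.4}$$
where an edge starts at its left or lower endpoint. We now fix noise with all these properties.

**Step 2: exponential decay up to $u_0$ implies (5.2) up to $u_0$.** Suppose that (5.1) and its dual hold for $u\le u_0$. We have
$$\frac d{du}\ln\mu^0_u(\Gamma)=\varepsilon\sum_{e\in\Lambda_L}\xi_e\big(\mu^0_u(\omega_e\mid\Gamma)-\mu^0_u(\omega_e)\big).$$
By (2.2), the conditional expectation equals $\mu^0_u(\omega_e)$ outside $\Gamma$ and $\mu^1_u(\omega_e)$ inside, up to $Ce^{-c\,d(e,\Gamma)}$.

Again by (2.2), and by the bound on the noise, the truncation in $\chi_{e,r}(u)$ is inactive when $B(e,r)\subset\Lambda_L$. Thus
$$\mu^1_u(\omega_e)-\mu^0_u(\omega_e)=\Delta+\sum_r\chi_{e,r}(u)+O\big(e^{-c\,d(e,\partial\Lambda_L)}\big).$$
Summing over the edges inside $\Gamma$, the derivative equals
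$$G([\Gamma]\cap\Lambda_L)+\sum_{e\text{ starting in }[\Gamma]\cap\Lambda_L}Y_e(u)+O(\varepsilon^{1/3}|\Gamma|).$$
Integrating and using (5.4) gives (5.2) for $u\le u_0$. The error term does not depend on $u_0$.

**Step 3: continuity.** Combine (5.2), (5.3) and Proposition 4.2. For $\varepsilon$ small and $u\le u_0$,
$$\sum_{\Gamma\in\mathcal L_n(x)}\mu^0_u(\Gamma)\le Ce^{-cn/2}.$$
A cluster reaching distance $r$ from $x$ is bounded by a contour of length at least $r$. So (5.1) holds for $u\le u_0$ with $C_0/2$ in place of $C_0$. The dual statement follows in the same way, after including the dual versions of the conditions in Step 1.

Only finitely many edges are tilted, so the density of $\mu^b_u$ with respect to $\mu^b_{u_0}$ tends uniformly to one as $u\to u_0$. The set of admissible $u_0$ is therefore open and closed in $[0,1]$. It contains $0$ by Proposition 4.2, so it is all of $[0,1]$. ∎

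## 6. Proof of Theorem 1.1

### 6.1. Below the breakup length

The measure $\phi^0_{\Lambda_L,\varepsilon}$ is dominated by $\mu^0_1$, and $\phi^1_{\Lambda_L,\varepsilon}$ dominates $\mu^1_1$. So the exponential decay follows from Proposition 5.1.

By (2.2), with high probability
$$\phi^1_{\Lambda_L,\varepsilon}(\omega_{e_0})-\phi^0_{\Lambda_L,\varepsilon}(\omega_{e_0})=d_{e_0,r}(1)+O(e^{-cr}).$$
Letting $\varepsilon\to0$ and then $r\to\infty$ gives $\Delta_\varepsilon(L)\to\Delta$. ∎

### 6.2. Cheap circuits near the breakup length

Let $\mathcal A_\ell$ be the event that an open circuit in $\Lambda_{1.1\ell}$ surrounds $\Lambda_{0.9\ell}$.

**Lemma 6.1.** *For each $\rho>0$ there is $t_1<t_c$ such that, for $\ell=\lfloor\exp(t_1\varepsilon^{-4/3})\rfloor$ and $\varepsilon$ small,*
$$\mathbb E\big[-\ln\phi^0_{\Lambda_{2\ell},\varepsilon}(\mathcal A_\ell)\big]\le\rho\,\ell .$$

*Proof.* Take $t_1$ close to $t_c$, so that the flow (1.1) started from $\nu$ has nearly vanished. With high probability, Proposition 3.4 gives a polygon $P$ close to $\partial\Lambda_\ell$ with
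$$\nu(P)-G(P)\le\rho\ell/4,\qquad|P|\le C\ell .$$
Apply Proposition 4.3 with $\eta=\rho/(4C)$. Every contour $\Gamma$ of the kind described there implies $\mathcal A_\ell$. It also satisfies $|\Gamma|\le Cw|P|$ and $G([\Gamma])=G(P)+o(\ell)$.

Use Proposition 5.1 in the box $\Lambda_{2\ell}$. Conditioning on $\Gamma$ makes the edges outside this box more likely to be closed. Therefore
$$\phi^0_{\Lambda_{2\ell},\varepsilon}(\Gamma)\ge\mu^0_1(\Gamma)\ge\phi^0(\Gamma)\,e^{G(P)-o(\ell)} .$$
At most $Cw$ such contours can be present at once. Summing over $\Gamma$ gives $\phi^0_{\Lambda_{2\ell},\varepsilon}(\mathcal A_\ell)\ge e^{-2\rho\ell/3}$ with high probability.

For every realisation of the noise, opening a fixed circuit bounds $-\ln\phi^0_{\Lambda_{2\ell},\varepsilon}(\mathcal A_\ell)$ by the sum of $C+\varepsilon|\xi_e|$ along that circuit. So the exceptional event contributes $o(\ell)$ to the expectation. ∎

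### 6.3. Above the breakup length

Fix $t>t_c$ and $L=\lfloor\exp(t\varepsilon^{-4/3})\rfloor$. Since $\Delta_\varepsilon$ is non-increasing and $t>t_c$ is arbitrary, it suffices to show that $\Delta_\varepsilon(3L)\to0$. Suppose instead that $\Delta_\varepsilon(3L)\ge\Delta_0>0$ along a sequence $\varepsilon\to0$. Let $\rho>0$ be small, and take $\ell$ from Lemma 6.1.

For a finite edge set $D$, put $X(D)=\ln Z^1(D)-\ln Z^0(D)$. Then
$$\partial_{\xi_e}X(D)=\varepsilon\big(\phi^1_{D,\varepsilon}(\omega_e)-\phi^0_{D,\varepsilon}(\omega_e)\big),\qquad e\in D .$$
This derivative is non-negative and non-increasing in $D$. If $D\subset\Lambda_L$, its mean is at least $\varepsilon\Delta_0$. In particular, for $S\subset D$, the difference $X(D)-X(D\setminus S)$ is increasing in the noise on $S$ and decreasing in the noise on $D\setminus S$.

Run the tent construction on $[-L/2,L/2]$ with
$$J=\Big\lfloor\frac{t-t_c}4\,\varepsilon^{-4/3}\Big\rfloor,\qquad\beta=J^{-1/2}.$$
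The noise of a core is the sum of $\xi_e$ over the edges with midpoint in it. All intervals used have length at least $J^2\ell$.

Extend $f$ by zero. Let $D_i$ be the set of edges of $\Lambda_L$ with midpoint above the graph after $i$ decisions, and let $D$ be the final set. Let $X'$ be defined like $X$, from an independent copy of the noise. We estimate $\mathbb E[X'(D)-X(D)]$ from both sides.

**Lower bound.** Let $S$ be the $i$-th tent, and let $n$ be the number of edges in its core. Let $Y$ be the noise of the core divided by $\sqrt n$. Condition on the earlier decisions.

The accepted cores are not in $D_{i-1}$. The rejected ones lie in $D_{i-1}\setminus S$ and are conditioned to have negative sum. This conditioning can only increase the mean of $X(D_{i-1})-X(D_{i-1}\setminus S)$ given $Y$.

Let $\psi(y)$ be the mean of this difference given $Y=y$, with all other noise unconditioned. Then $0\le\psi'\le\varepsilon\sqrt n$ and $\mathbb E\psi'(Y)\ge\varepsilon\sqrt n\,\Delta_0$. The $i$-th step thus adds to $\mathbb E[X'(D_i)-X(D_i)]$ at least
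$$\mathbb E\big[\psi(Y)(\mathbf 1_{Y>0}-\tfrac12)\big]=\frac12\int\psi'(y)\,\mathbb P(Y>|y|)\,dy\ \ge\ c(\Delta_0)\,\varepsilon\sqrt n .$$
For the last inequality, restrict to $|y|\le y_0$, where $\mathbb P(|Y|>y_0)=\Delta_0/2$.

A core over an interval $I$ has $n\ge c\beta|I|^2$. Summing over all tents,
$$\mathbb E[X'(D)-X(D)]\ge c(\Delta_0)\,\varepsilon LJ\sqrt\beta\ \ge\ c(\Delta_0)\,(t-t_c)^{3/4}L . \tag{6.1}$$

**Upper bound.** Condition on all decisions, and let $R$ be the union of the rejected cores. The noise on $D\setminus R$ is unconditioned.

We have $e^{X(D)}=\phi^0_{D,\varepsilon}(F)$, where $F=q^{k^1-k^0}$ is increasing. Hence
$$m_0\le e^{X(D)}\le m_1,$$
where $m_b$ is the expectation of $F$ given that all edges of $R$ have state $b$. Both $m_0$ and $m_1$ depend only on the noise in $D\setminus R$. Therefore the conditional mean of $X'(D)-X(D)$ is at most that of $\ln(m_1/m_0)$.

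Choose a circuit of $\ell\mathbb Z^2$ that follows the graph of $f$ shifted upwards by $20\ell\sqrt J$, and then the sides and top of $\Lambda_L$ at distance about $10\ell$. Since $\int|f'|\le L$, it has at most $CL/\ell$ vertices.

The slopes of $f$ are at most $\sqrt J$, and the rejected cores are at least $J^{3/2}\ell/12$ above the graph. So the boxes of radius $2\ell$ around these vertices lie in $D\setminus R$, and the circuit surrounds a connected set $R'\supset R$ that avoids them.

If the translates of $\mathcal A_\ell$ occur at all these vertices, then an open circuit surrounds $R'$. By FKG and monotonicity, given that $R$ is closed, this has probability at least
$$p:=\prod_x\phi^0_{\Lambda_{2\ell}(x),\varepsilon}(x+\mathcal A_\ell).$$
Condition on the innermost open circuit around $R'$. Neither $F$ nor the law outside changes if we open all edges inside it. So the conditional mean of $F$ is at least $m_1$, and $m_0\ge p\,m_1$. Lemma 6.1 now gives
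$$\mathbb E[X'(D)-X(D)]\le\mathbb E[-\ln p]\le C\rho L . \tag{6.2}$$

The constants in (6.1) and (6.2) do not depend on $\rho$. For $\rho$ small the two bounds contradict each other. Hence $\Delta_\varepsilon(3L)\to0$. ∎

## References

[And96] B. Andrews, *Contraction of convex hypersurfaces by their affine normal*, J. Differential Geom. 43 (1996).

[AW90] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).

[Bin83] K. Binder, *Random-field induced interface widths in Ising systems*, Z. Phys. B 50 (1983).

[BKW76] R. J. Baxter, S. B. Kelland, F. Y. Wu, *Equivalence of the Potts model or Whitney polynomial with an ice-type model*, J. Phys. A 9 (1976).

[CJ97] J. Cardy, J. L. Jacobsen, *Critical behavior of random-bond Potts models*, Phys. Rev. Lett. 79 (1997).

[CS20] J. Calder, C. K. Smart, *The limit shape of convex hull peeling*, Duke Math. J. 169 (2020).

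[DA26] L. D'Alimonte, *Baxter's formulas for planar critical FK-percolation with $q>4$ and the isotropic antiferroelectric 6-vertex model*, arXiv:2612.13690.

[DGH+21] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, *Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[DGO25] M. Dober, A. Glazman, S. Ott, *Discontinuous transition in 2D Potts: I. Order-disorder interface convergence*, arXiv:2502.04129.

[DGO26] M. Dober, A. Glazman, S. Ott, *Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon*, arXiv:2604.21669.

[DHP24] P. Dario, M. Harel, R. Peled, *Quantitative disorder effects in low-dimensional spin systems*, Comm. Math. Phys. 405 (2024).

[DHX23] J. Ding, F. Huang, A. Xia, *A phase transition and critical phenomenon for the two-dimensional random field Ising model*, preprint (2023).

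[DW23] J. Ding, M. Wirth, *Correlation length of the two-dimensional random field Ising model via greedy lattice animal*, Duke Math. J. 172 (2023).

[GP23] A. Glazman, R. Peled, *On the transition between the disordered and antiferroelectric phases of the 6-vertex model*, Electron. J. Probab. 28 (2023).

[Gri06] G. Grimmett, *The Random-Cluster Model*, Springer (2006).

[HS24] F. Hernandez, D. Spector, *Fractional integration and optimal estimates for elliptic systems*, Calc. Var. Partial Differential Equations 63 (2024).

[IM75] Y. Imry, S.-K. Ma, *Random-field instability of the ordered state of continuous symmetry*, Phys. Rev. Lett. 35 (1975).

[IW79] Y. Imry, M. Wortis, *Influence of quenched impurities on first-order phase transitions*, Phys. Rev. B 19 (1979).

[LS89] T. Leighton, P. Shor, *Tight bounds for minimax grid matching with applications to the average case analysis of algorithms*, Combinatorica 9 (1989).

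[LSS97] T. M. Liggett, R. H. Schonmann, A. M. Stacey, *Domination by product measures*, Ann. Probab. 25 (1997).

[OPW25] F. Otto, M. Palmieri, C. Wagner, *On minimizing curves in a Brownian potential*, preprint (2025).

[ST94] G. Sapiro, A. Tannenbaum, *On affine plane curve evolution*, J. Funct. Anal. 119 (1994).

[Tal21] M. Talagrand, *Upper and Lower Bounds for Stochastic Processes*, 2nd ed., Springer (2021).
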